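# A smooth surface of degree $d$ in $\mathbb P^3$ contains fewer than $\frac{35}{4}d^2$ lines

Claude

*Autonomous unpublished manuscript*

**Abstract.** Since Salmon and Clebsch (1861), the best upper bound for the number of lines on a smooth surface of degree $d$ in $\mathbb P^3$ has had leading term $11d^2$. We lower the leading term to $\frac{35}{4}d^2$. The new bound holds in characteristic $0$ and in characteristic $p>d$, and it improves the best known bound in every degree $d\ge5$. We also prove the Boissière–Sarti bound $d(7d-12)$ for all surfaces with only finitely many lines of five-fold contact. This second bound is attained by the Maschke octic.

## 1. Introduction

Let $X=\{f=0\}\subset\mathbb P^3$ be a smooth surface of degree $d$ over an algebraically closed field $\mathbb K$ of characteristic $0$ or $p>d$. Let $N$ be the number of lines on $X$. The *contact* of a line $\ell$ with $X$ at a point $P$ is the order of vanishing of $f|_\ell$ at $P$.

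The maximum of $N$ is $27$ for $d=3$ and $64$ for $d=4$ [Se, RS1]. It is unknown for every $d\ge5$. The known upper bounds are:

- $N\le 11d^2-24d$, due to Salmon and Clebsch [Cl];
- $N\le 11d^2-28d+12$, stated by Segre [Se];
- $N\le 11d^2-30d+18$, due to Bauer and Rams [BR], the best bound for $d\ge6$;
- $N\le127$ for $d=5$, due to Rams and Schütt [RS2].

The general bounds differ only in their lower-order terms. Our main result improves the leading term.

**Theorem A.** *Every smooth surface of degree $d\ge5$ satisfies*
$$N\le \frac{5d\,(7d^2-28d+30)}{4d-7}<\frac{35}{4}\,d(d-2).$$

The Fermat surface has $3d^2$ lines, and better complex examples are known in a few degrees [CHM, BS, YZ]. Boissière and Sarti [BS] obtained the bound $d(7d-12)$ by imposing extra conditions on the lines of $X$. They observed that it agrees with the record examples in degrees $4,6,8,12$. We prove this bound under a finiteness condition, with no assumption on how the lines of $X$ meet.

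**Theorem B.** *Let $d\ge5$. Suppose that only finitely many lines of $\mathbb P^3$ have contact at least $5$ with $X$ at some point. Then*
$$N\le d(7d-12).$$
*The complex Maschke octic satisfies the hypothesis and has $N=352=8(7\cdot8-12)$.*

| $d$ | 5 | 6 | 8 | 10 | 12 |
|---|---|---|---|---|---|
| previous upper bound | 127 | 234 | 482 | 818 | 1242 |
| **Theorem A** | **125** | **201** | **406** | **681** | **1027** |
| Theorem B (with its hypothesis) | 115 | 180 | 352 | 580 | 864 |
| best known example | 85 | 180 | 352 | 356 | 864 |

Theorem A is unconditional. We have not been able to remove the hypothesis of Theorem B, so the exact maximum remains open.

**Method.** The classical bound is the degree of the flecnodal curve, the locus of points at which some line has contact at least $4$. Lifted to the variety of pointed tangent lines, this curve has a second degree, its Plücker degree, which is about $6d^3$. The lines of $X$ contribute nothing to it. We show that the rest of the curve has Plücker degree at most $(8d-14)/3$ times its ordinary degree. The rest must therefore have ordinary degree at least about $\frac94d^2$, which leaves about $\frac{35}4d^2$ for the lines.

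For the simplest components, this estimate extends Segre's count of the $8d-14$ lines that can meet a line of the first kind [Se]. There are two difficulties.

1. At some points every tangent line is flecnodal. Such points contribute Plücker degree but no ordinary degree, and on the Fermat surface they carry almost all of the Plücker degree. Section 3 controls them by a sharp local inequality.
2. Both asymptotic directions may be flecnodal along a curve. Section 4 handles this case.

From now on $d\ge5$. The lines on $X$ are rigid, since $L^2=2-d<0$, so $N$ is finite.

## 2. The flecnodal cycle

### Contact loci

We use the standard framework of [EH, Ch. 11]. Let
$$\pi: W=\{(P,\ell): P\in X,\ \ell \text{ tangent to } X \text{ at } P\}\to X$$
be the projectivized tangent bundle. Let $H$ and $\sigma$ be the pullbacks of the hyperplane class and the Plücker class. Both are nef.

The tautological subbundle $\mathcal A\subset\pi^*T_X$ has class $2H-\sigma$. Since $K_X=(d-4)H$ and $c_2(X)=(d^2-4d+6)H^2$, the projective bundle relation reads $\sigma^2-d\sigma H+(d^2-2d+2)H^2=0$. Hence
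$$H^3=0,\quad \sigma H^2=d,\quad \sigma^2H=d^2,\quad \sigma^3=2d(d-1),\quad K_W=(2d-4)H-2\sigma .$$

Let $Z_m\subset W$ be the scheme where the contact is at least $m$. It is the zero scheme of the section defined by $f$ in a bundle of relative principal parts. On $W$ this bundle has graded pieces of classes $T_2,\dots,T_{m-1}$, where
$$T_j=j\sigma+(d-2j)H .$$
In particular, $Z_{j+1}$ is cut out in $Z_j$ by a section $t_j$ of $T_j$.

Locally, choose affine coordinates in which $X$ is a graph $z=\phi(x,y)$. This means that $x,y$ are étale coordinates on $X$ and $\phi=z|_X$. Let $u$ be the slope of the tangent direction $\partial_x+u\partial_y$. For $j\le d$ the integer $j!$ is invertible, so we may take
$$t_j=(\partial_x+u\partial_y)^j\phi .$$

The quadratic form $d^2\phi$ is the local expression of the second fundamental form $\mathrm{II}\in H^0(X,S^2\Omega_X(d))$. Its isotropic directions are the *asymptotic directions*.

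**Lemma 1.** *The form $\mathrm{II}$ vanishes at only finitely many points.*

*Proof.* At such a point the Hessian quadratic form of $f$ on $\mathbb K^4$ vanishes on $\ker df$. It therefore equals $df\cdot w$ for a unique linear form $w$. Since $df$ vanishes nowhere, along an integral curve of such points $w$ is a regular section of $\mathcal O(-1)^4$. Thus $w=0$, and the Hessian vanishes along the curve. Euler's identity gives $(d-1)\,df=0$ there, a contradiction. ∎

We use the following theorem of McCrory–Shifrin [MS] in characteristic $0$ and of Voloch [Vo] for $p>d$; see also [BR, §2]:

> At a general point of $X$, no line has contact at least $4$.

Together with Lemma 1, this shows that $Z_4$ has pure dimension one. Its cycle $F=[Z_4]$ has class $T_2T_3$, so
$$H\cdot F=d(11d-24),\qquad \sigma\cdot F=2d(d-3)(3d-2). \tag{1}$$
Locally on $X$, the divisor $\pi_*F$ is defined by the resultant $\rho$ of the binary forms $d^2\phi$ and $d^3\phi$. This resultant is homogeneous of degree $3$ in the second derivatives of $\phi$ and of degree $2$ in the third derivatives.

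### Reduction of Theorem A to two propositions

A line $L\subset X$ lifts to the curve $\tilde L=\{(P,L):P\in L\}\subset Z_4$, with $H\cdot\tilde L=1$ and $\sigma\cdot\tilde L=0$. As a set, $Z_{d+1}$ is the union of these lifts.

A fibre $\Phi_P=\pi^{-1}(P)$ has $H\cdot\Phi_P=0$ and $\sigma\cdot\Phi_P=1$. We call an irreducible curve in $W$ *horizontal* if it is not a fibre. Write
$$F=\sum_{L\subset X}\tilde L+R+\sum_P\nu_P\Phi_P, \tag{2}$$
where $R$ is an effective cycle of horizontal curves. We have $\nu_P>0$ exactly when the tangent plane section at $P$ has multiplicity at least $4$ at $P$.

Let $C$ be a horizontal curve and $q$ a point of its normalization. Let $b(q)$ be the order of vanishing of $\mathrm{II}$ at $q$, that is,
$$b(q)=\min(\operatorname{ord}_q\phi_{xx},\ \operatorname{ord}_q\phi_{xy},\ \operatorname{ord}_q\phi_{yy}).$$
Put
$$b_P(C)=\sum_{q\mapsto P}b(q),\qquad b(C)=\sum_P b_P(C),\qquad b^*(C)=\sum_{P:\ \nu_P>0}b_P(C),$$
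and extend these functions linearly to cycles. Finally, set
$$\Psi=(8d-14)H-3\sigma .$$

**Proposition 2.** *If $\nu_P>0$, then $b_P(R)\ge4\nu_P$.*

**Proposition 3.** *We have $\Psi\cdot R\ge\frac34\,b^*(R)$.*

*Proof of Theorem A from the propositions.* By (1), $\Psi\cdot F=10d(7d^2-28d+30)$. The two propositions give $\Psi\cdot R\ge3\sum\nu_P$. Hence, by (2),
$$10d(7d^2-28d+30)=(8d-14)N+\Psi\cdot R-3\sum_P\nu_P\ \ge\ (8d-14)N .$$
The second inequality in the theorem is equivalent to $7d>22$. ∎

## 3. The local inequality: proof of Proposition 2

Take $P$ as the origin and $z=0$ as the tangent plane. Then $\phi\in\mathbb K[[x,y]]$ defines the tangent plane section, and its multiplicity $n$ satisfies $4\le n\le d$.

Let $\lambda$ be transcendental over $\mathbb K$, and let $K$ be a separable closure of $\mathbb K(\lambda)$. Put
$$\phi_{jk}=(\partial_x+\lambda\partial_y)^j\,\partial_y^k\,\phi,\qquad g=\phi_{20}.$$
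Write $I(\cdot,\cdot)$ for intersection multiplicity in $K[[x,y]]$. The number $\nu_P$ is the length of $Z_4$ at the generic point of $\Phi_P$, so
$$\nu_P=I(g,\phi_{30}).$$

Since $g=\phi_{xx}+2\lambda\phi_{xy}+\lambda^2\phi_{yy}$ and $\lambda$ is transcendental, we have $b_P(C)=I(g,\pi_*C)$ for every horizontal curve $C$. Every line of $X$ through $P$ is a component of $\{\phi=0\}$. Therefore
$$b_P(R)=I(g,\rho)-\sum_{L\ni P}I(g,L)\ \ge\ I(g,\rho)-I(g,\phi). \tag{3}$$

We compute these multiplicities with Puiseux series. Put $s=y-\lambda x$. Both $g$ and its restriction to $s=0$ have order $n-2$. Hence
$$g=(\text{unit})\cdot\prod_{i=1}^{n-2}\bigl(x-x_i(s)\bigr),\qquad x_i\in K[[s^{1/h}]],\quad \operatorname{ord}x_i\ge1,$$
where $\operatorname{ord}s=1$. This also holds in characteristic $p$, with $p\nmid h$: the Weierstrass polynomial has degree $n-2<p$, so its splitting field is tamely ramified.

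For any series $\chi$, the number $I(g,\chi)$ is the sum of the orders of $\chi$ along these roots. By (3), it suffices to show that along each root
$$\operatorname{ord}\rho-\operatorname{ord}\phi\ \ge\ 4\operatorname{ord}\phi_{30}. \tag{4}$$

Fix a root, and substitute $x=x_i(s)$ and $y=s+\lambda x_i(s)$ everywhere. We differentiate both along the root and with respect to the direction $\lambda$. A prime denotes $d/ds$. Let $\partial_\lambda$ act on coefficients, and define
$$\delta=\partial_\lambda-x\,\frac{d}{ds},\qquad w=\delta x .$$
The derivation $d/ds$ lowers orders by at most $1$, and $\delta$ does not lower orders. In particular, $\operatorname{ord}x'\ge0$ and $\operatorname{ord}w\ge1$. Since $y'=1+\lambda x'$ and $\delta y=\lambda w$, the chain rule gives
$$\phi_{jk}'=x'\phi_{j+1,k}+\phi_{j,k+1},\qquad \delta\phi_{jk}=w\,\phi_{j+1,k}+j\,\phi_{j-1,k+1}. \tag{5}$$

Put $\alpha=\operatorname{ord}\phi_{30}$, which is finite because $\nu_P$ is finite. Put $\beta=\operatorname{ord}\phi_{11}$. Applying (5) to $\phi_{20}=0$ gives
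$$2\phi_{11}=-w\,\phi_{30},\qquad \phi_{21}=-x'\phi_{30}.$$
Thus $\beta=\alpha+\operatorname{ord}w\ge\alpha+1$ and $\operatorname{ord}\phi_{21}\ge\alpha$. Next, (5) gives
$$\phi_{02}=\delta\phi_{11}-w\,\phi_{21},\qquad \phi_{12}=\phi_{11}'-x'\phi_{21},\qquad \phi_{03}=\phi_{02}'-x'\phi_{12}.$$
So all second derivatives of $\phi$ have order at least $\beta$, and all third derivatives have order at least $\alpha$. By Lemma 1, $\beta$ is finite. The homogeneity of the resultant gives
$$\operatorname{ord}\rho\ge3\beta+2\alpha .$$

Finally, (5) gives $\phi_{10}'=\phi_{11}$ and $\delta\phi=w\,\phi_{10}$. Hence $\operatorname{ord}\phi_{10}\le\beta+1$, and
$$\operatorname{ord}\phi\le\operatorname{ord}\delta\phi\le(\beta-\alpha)+(\beta+1).$$
Subtracting, we obtain $\operatorname{ord}\rho-\operatorname{ord}\phi\ge\beta+3\alpha-1\ge4\alpha$. This proves (4). ∎

## 4. Horizontal components: proof of Proposition 3

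### Conjugate curves

Let $C\subset Z_4$ be horizontal, with normalization $C^\nu$. On $C^\nu$, the pullback of $\mathrm{II}$ is a nonzero quadratic form on $\mathcal T=\pi^*T_X$, and $\mathcal A$ is isotropic. So there is a second line subbundle $\mathcal A'\subset\mathcal T$, possibly equal to $\mathcal A$, and a factorization
$$\mathrm{II}=\varepsilon\,\theta\,\theta'.$$
Here $\theta:\mathcal T\to\mathcal T/\mathcal A$ and $\theta':\mathcal T\to\mathcal T/\mathcal A'$ are the projections. The factor $\varepsilon$ is a section of a line bundle, and it vanishes to order $b(q)$ at each point $q$.

The subbundle $\mathcal A'$ defines a map $C^\nu\to Z_3$. We call its image $C'$ the *conjugate* of $C$. In general coordinates the two slopes satisfy $u+u'=-2\phi_{xy}/\phi_{yy}$, so $C^\nu\to C'$ is birational. Put
$$e=H\cdot C=H\cdot C',\qquad b=b(C)=b(C'),\qquad k=\sigma\cdot C,\qquad k'=\sigma\cdot C'.$$

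We have $\deg\mathcal A=2e-k$ and $\deg\mathcal T/\mathcal A=k-(d-2)e$, and similarly for $\mathcal A'$. Taking degrees in the factorization gives
$$k+k'+b=(3d-4)e. \tag{6}$$

If $\mathcal A'\ne\mathcal A$, let $\omega(q)$ be the order of vanishing of $\mathcal A'\to\mathcal T/\mathcal A$ at $q$. In coordinates where both slopes are finite at $q$, we have $\omega(q)=\operatorname{ord}_q(u'-u)$. By (6),
$$\sum_q\omega(q)=k+k'-de=(2d-4)e-b. \tag{7}$$

Define $\Theta(C)=\Psi\cdot C-\frac34b$. Again by (6),
$$\Theta(C)=3k'+\tfrac94b-(d+2)e,\qquad \Theta(C)+\Theta(C')=(7d-16)e+\tfrac32b. \tag{8}$$

### Two lemmas on contact along a curve

**Lemma 4.** *Let $C\subset Z_4$ be horizontal, with $\mathcal A'\neq\mathcal A$, and suppose that $C$ is not one of the curves $\tilde L$. Let $\mu$ be its multiplicity in $F$. For general $(P,\ell)\in C$, the line $\ell$ is transverse to $\pi(C)$ at $P$ and has contact exactly $\mu+3$ with $X$ there. Moreover $\mu+3\le d$.*

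*Proof.* At the generic point of $C$ we have $\partial_ut_2\neq0$, so $Z_3$ is étale over $X$ there. The vector field
$$D=\partial_x+u\partial_y-\frac{t_3}{\partial_ut_2}\,\partial_u$$
satisfies $Dt_2=0$, so it is tangent to $Z_3$. It also satisfies $Dt_j\equiv t_{j+1}\pmod{t_3}$.

Let $\eta$ be a local equation of $C$ in $Z_3$. Then $t_3$ has order $\mu$ along $C$. If $D\eta\in(\eta)$, then all $t_j$ with $j\ge3$ vanish on $C$. This gives $C\subset Z_{d+1}$, which is excluded. So $D\eta$ is a unit at the generic point, which is the transversality statement.

By induction, $\operatorname{ord}_Ct_{3+i}\ge\mu-i$. Since $C\not\subset Z_{d+1}$, it follows that $\mu\le d-3$. The integers $1,\dots,\mu$ are therefore invertible in $\mathbb K$. The same induction now gives $\operatorname{ord}_Ct_{3+i}=\mu-i$ for $0\le i\le\mu$. ∎

**Lemma 5.** *Let $C\ne C'$ be conjugate components of $Z_4$, and suppose that $\pi(C)$ is not a line. Let $\mu,\mu'$ be their multiplicities in $F$, and put $m=\mu+3$ and $m'=\mu'+3$. If $\mu>3\mu'$, then:*

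(a) *$m'\le5$;*

(b) *the section $t_{m'}$ on $C'$ vanishes to order at least $\frac32\omega(q)$ at every $q\in C^\nu$.*

*Proof.* Fix a nonzero $\mathbb K$-derivation of $\mathbb K(C)$, denoted by a dot.

(a) Take a general point of $C$. Choose affine coordinates in which its two asymptotic lines are the $x$-axis, for $C$, and the $y$-axis, for $C'$. By the transversality in Lemma 4, the lines of $C$ near this point sweep out a smooth formal surface $z=\psi(x,y)$. They have contact at least $m$ with $X$, so $\psi\equiv\phi\pmod{(x,y)^m}$. Since $m'<m$, the series $\psi(0,y)$ has order exactly $m'$.

The lines of $C$ meet the plane $x=0$ in the points $(0,y,\psi(0,y))$, and this $y$ is a local parameter on $C$. The last coordinate is a Plücker coordinate of the line. So, at a general point of $C$, some linear form in the Plücker coordinates vanishes to order exactly $m'$.

On the other hand, the six Plücker coordinates satisfy a common monic linear differential equation over $\mathbb K(C)$, of some order $j\le6$. At a general point its coefficients are regular, and the derivation is regular and nonzero. A solution cannot vanish there to an order $m'$ with $j\le m'\le d$. Indeed, its $j$-th derivative would have order exactly $m'-j$, while all lower derivatives would have larger order. Hence $m'<j\le6$.

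(b) Work in coordinates near $q$ in which both slopes $u,u'$ are regular. On $C^\nu$ put
$$\gamma_j=\tfrac1{j!}(\partial_x+u\partial_y)^j\partial_y\phi\qquad(1\le j\le m-2).$$
These functions are regular at $q$. For $2\le j\le m-2$, differentiate the identity $t_j=0$ along $C$ and use $t_{j+1}=0$. This gives
$$(\dot y-u\dot x)\,\gamma_j+\dot u\,\gamma_{j-1}=0 .$$
By Lemma 4, $\dot y-u\dot x\ne0$ in $\mathbb K(C)$. So $\gamma_1,\dots,\gamma_{m-2}$ form a geometric progression, and
$$\gamma_{m'-1}^{\,\mu}=\gamma_1^{\,\mu-\mu'-1}\,\gamma_{m-2}^{\,\mu'+1}.$$

From $t_2(u)=t_2(u')=0$ we get $2\gamma_1=-(u'-u)\phi_{yy}$. Thus $\operatorname{ord}_q\gamma_1\ge\omega(q)$. Since $\mu\ge3\mu'+1\ge2(\mu'+1)$, it follows that $\operatorname{ord}_q\gamma_{m'-1}\ge\frac12\omega(q)$.

Finally, $t_{m'}(u)=0$ because $m'<m$. Expanding in the slope gives
$$t_{m'}(u')\equiv m'!\,\gamma_{m'-1}\,(u'-u)\pmod{(u'-u)^2},$$
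which proves (b). ∎

### The four cases

Group the components of $R$ by conjugacy. It suffices to prove $\Psi\cdot R_0\ge\frac34b^*(R_0)$ for the part $R_0$ of $R$ supported on each set $C\cup C'$. Since $b^*\le b$, the inequality $\Theta(R_0)\ge0$ is always sufficient.

**Case 1: $C'=C$.** The second formula in (8) gives $\Theta(C)\ge0$.

**Case 2: $C'\not\subset Z_4$.** The section $t_3$ is nonzero on $C'$ and has degree $3k'+(d-6)e$. Since $t_3(u)=0$, the function $t_3(u')$ is divisible by $u'-u$. By (7),
$$3k'+(d-6)e\ge(2d-4)e-b .$$
Thus $3k'+b\ge(d+2)e$, and (8) gives $\Theta(C)\ge0$.

**Case 3: $C\neq C'$, both lie in $Z_4$, and $\pi(C)$ is a line $L$.** One of the two curves is $\tilde L$, say $C'=\tilde L$. Then $e=1$ and $k'=0$. By (7), $b\le2d-4$, so $\Theta(\tilde L)=8d-14-\frac34b\ge0$. It remains to prove
$$\Psi\cdot C=3b-(d+2)\ \ge\ \tfrac34\,b^*(C). \tag{9}$$

Centre the coordinates at a point $q\in L$, with $L=\{y=z=0\}$ and tangent plane $z=0$. Write
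$$f\equiv yA(x)+zB(x)\pmod{(y,z)^2},\qquad \phi=a_1(x)y+a_2(x)y^2+a_3(x)y^3+\cdots. \tag{10}$$
Here $\deg A,\deg B\le d-1$, $A(0)=0\ne B(0)$, and $a_1=-A/B$. In this case primes on the $a_i$ denote $d/dx$.

Along $L$ we have $\mathrm{II}=2\,dy\,(a_1'\,dx+a_2\,dy)$, and $a_1'\neq0$ because the two directions differ. Put $r(q)=\operatorname{ord}a_1'$. Then
$$r(q)\le d-2,\qquad b(q)=\min(r(q),\operatorname{ord}a_2),\qquad \omega(q)=r(q)-b(q).$$
By (7), $\sum_q r(q)=2d-4$.

The direction of $C$ is $(v,1)$ with $v=-a_2/a_1'$. The condition $C\subset Z_4$ reads $3v^2a_1''+6va_2'+6a_3=0$, or equivalently
$$\left(\frac{a_2^2}{a_1'}\right)'=2a_3. \tag{11}$$
A pole of $a_2^2/a_1'$ would have order at most $d-2$, so its derivative would also have a pole. Hence $a_2^2/a_1'$ is regular. This gives $b(q)\ge r(q)/2$ for every $q$, and therefore $b\ge d-2$.

If $d\ge6$, or if $d=5$ and $b\ge4$, then $\frac94b\ge d+2$, and (9) follows.

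If $d=5$ and $b=3$, then $b(q)=r(q)/2\le\frac32$ for all $q$. A point with $\nu_P>0$ has $b(q)\ge2$, so $b^*(C)=0$. Now (9) reads $2\ge0$.

**Case 4: $C\ne C'$, both lie in $Z_4$, and $\pi(C)$ is not a line.** Name the curves so that $R_0=\mu C+\mu'C'$ with $\mu\ge\mu'\ge1$. By (8),
$$\Theta(R_0)\ \ge\ \mu'(7d-16)e+(\mu-\mu')\,\Theta(C). \tag{12}$$

Suppose first that $\mu\le3\mu'$. By (8), $\Theta(C)\ge-(d+2)e$. Since $7d-16\ge2(d+2)$, the right side of (12) is nonnegative.

Suppose now that $\mu>3\mu'$. By Lemma 4, $t_{m'}$ is a nonzero section of $T_{m'}$ on $C'$. Lemma 5(b) and (7) give
$$m'k'+(d-2m')e\ \ge\ \tfrac32\bigl((2d-4)e-b\bigr).$$
Since $4\le m'\le5$ and $k'\ge0$, this implies $5k'+\frac32b\ge(2d+2)e$. Hence
$$3k'+\tfrac94b\ \ge\ \tfrac65(d+1)e\ \ge\ (d+2)e .$$
So $\Theta(C)\ge0$ by (8), and $\Theta(R_0)\ge0$ by (12).

This proves Proposition 3 and completes the proof of Theorem A. ∎

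## 5. Proof of Theorem B

A general surface of degree $d$ has $5d(d-4)(7d-12)$ lines of five-fold contact. This classical number is $T_2T_3T_4$, as one checks from (1). We show that each line on $X$ accounts for at least $5(d-4)$ of them.

The curves $\tilde L$ are smooth and pairwise disjoint. Let $\Lambda$ be their union. For an irreducible curve $C\subset W$ not contained in $\Lambda$, let $i(C)$ be the degree of the scheme-theoretic preimage of $\Lambda$ in $C^\nu$. The following statement is more precise than the bound in Theorem B.

**Proposition 6.** *If $N>d(7d-12)$, then there is an irreducible curve $C\subset Z_5$, not contained in $\Lambda$, with $i(C)>T_4\cdot C$.*

Such a curve gives infinitely many lines of contact at least $5$, because a line not on $X$ meets $X$ in finitely many points. So Proposition 6 implies the bound.

*Proof.* Let $\widehat W\to W$ be the blow-up along $\Lambda$, with exceptional divisor $E$. By adjunction, the normal bundle of each $\tilde L$ has degree $-K_W\cdot\tilde L-2=2-2d$. Also $(T_2+T_3+T_4)\cdot\tilde L=3d-18$. The intersection formulas for a blow-up give
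$$\begin{aligned}(T_2-E)(T_3-E)(T_4-E)&=T_2T_3T_4-(3d-18)N-(2d-2)N\\&=5(d-4)\bigl(d(7d-12)-N\bigr).\end{aligned}\tag{13}$$

The section defining $Z_4$ vanishes on $\Lambda$. Pull it back to $\widehat W$, divide by the equation of $E$, and call the resulting zero scheme $\widehat Z$. We claim that $\widehat Z\cap E$ lies in finitely many fibres of $E\to\Lambda$.

In the coordinates (10) we have $\tilde L=\{y=u=0\}$, and
$$t_j\equiv a_1^{(j)}\,y+j\,a_1^{(j-1)}\,u\pmod{(y,u)^2}.$$
The determinant of these two linear forms for $j=2,3$ is $3(a_1'')^2-2a_1'a_1'''$. We must show that it is not identically zero.

Since $X$ is smooth, the map $a_1=-A/B:L\to\mathbb P^1$ has degree $d-1$. It is separable and has a ramification point. Centre the coordinates there, so that $a_1=cx^n+\cdots$ with $c\ne0$ and $2\le n\le d-1$. The determinant then has leading term $c^2n^2(n^2-1)x^{2n-4}$. This is nonzero by our assumption on the characteristic, which proves the claim.

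Thus $\widehat Z$ is a curve, and its cycle is effective of class $(T_2-E)(T_3-E)$. Its components are of two types.

- A fibre of $E\to\Lambda$. On it, $T_4-E$ has degree $1$.
- The strict transform of a component $C\not\subset\Lambda$ of $Z_4$. On it, $T_4-E$ has degree $T_4\cdot C-i(C)$. If $C\not\subset Z_5$, this degree is nonnegative, since $t_4|_C$ is a nonzero section of $T_4$ lying in the ideal of $\Lambda$.

If $N>d(7d-12)$, then (13) is negative. So $T_4-E$ has negative degree on some component, and that component gives the required curve. ∎

### The Maschke octic

Let $\mathbb K=\mathbb C$ and
$$f=\sum_ix_i^8+14\sum_{i<j}x_i^4x_j^4+168\,x_0^2x_1^2x_2^2x_3^2 .$$
This surface is smooth and contains exactly $352$ lines [BS]. The form $f$ is invariant under the reflection group $G_{31}$; see [Bo]. We check that $Z_5$ contains no curve outside $\Lambda$.

The group $G_{31}$ has degrees $8,12,20,24$, and $3$ is a regular number for it [LT]. Let $\zeta$ be a primitive cube root of unity. By Springer's theorem [Sp, Theorem 4.2], a $\zeta$-regular element has eigenvalues $\zeta,\zeta,\zeta^2,\zeta^2$ and centralizer of order $12\cdot24$. It therefore has $8\cdot20=160$ conjugates. Their $\zeta$-eigenspaces are distinct, because regular vectors have trivial stabilizer. We obtain $160$ lines in $\mathbb P^3$.

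Diagonalize such an element. By invariance, every monomial of $f$ has degree $\equiv1\pmod3$ in the two coordinates that vanish on the corresponding line $L$. So $L\subset X$, and along $L$ we have $\phi=a_1(x)y+O(y^4)$. By (11), the conjugate of $\tilde L$ is a second component of $Z_4$ over $L$.

By (1), $H\cdot F=512=352+160$. Hence the horizontal part of $F$ consists exactly of the $352$ lifts and these $160$ conjugates, each with multiplicity one. By Lemma 4, the conjugates are not contained in $Z_5$.

Suppose finally that a fibre $\Phi_P$ lies in $Z_5$. Then the tangent plane section at $P$ has multiplicity $n\ge5$, so $\rho$ has multiplicity at least $3(n-2)+2(n-3)>2n$ at $P$. But $\pi_*F$ consists of lines with multiplicity at most $2$, and at most $n$ of them pass through $P$. This is a contradiction.

Thus $Z_5\setminus\Lambda$ is finite, and the Maschke octic satisfies the hypothesis of Theorem B. ∎
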